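\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\inv}{^{-1}}
\newcommand{\ssl}{/\!\!/}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Hb}{\mathrm{H}_{b}}
\newcommand{\Hcb}{\mathrm{H}_{cb}}

\begin{document}

\title{Locally compact completions of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reid and Wesolek showed that a totally disconnected locally compact (t.d.l.c.)\ completion of a group $G$ is determined, up to a compact normal subgroup, by a commensurated subgroup of $G$. We extend their theorem to all commensurated approximate subgroups. The completions are now principal bundles over proximal flows. They always exist, one of them is universal, and the locally compact structure group is unique up to compact kernels. We also show that every completion is a group of means on $G$ under convolution. It follows that a homomorphism with dense image in a t.d.l.c.\ group, or in a second countable locally compact group, induces a split isometric injection on bounded cohomology in all degrees. In particular, the bounded cohomology of the free group of rank two is infinite-dimensional in every degree $n\ge 2$.
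\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $U$ be an open commensurated subgroup of a topological group $G$. By constructions of Schlichting \cite{Sch} and Belyaev \cite{Bel}, there is a homomorphism with dense image from $G$ to a totally disconnected locally compact (t.d.l.c.)\ group under which $U$ is the preimage of a compact open subgroup. Reid and Wesolek \cite{RW} described all such homomorphisms. Each target is a group of Cauchy filters on $G$, and it lies between the Belyaev and the Schlichting completion, the connecting maps having compact kernels. So the commensurability class of $U$ always has a completion, and it determines the completion up to a compact normal subgroup.

When the target is an arbitrary locally compact group, $U$ becomes an approximate subgroup, and the known theories each lose one half of this statement. If one insists on homomorphisms, then uniqueness survives (Machado \cite{Mac1}), but existence fails \cite{HKP,Mac1}. Hrushovski \cite{Hru} restored existence by allowing quasi-homomorphisms with a compact normal error set. The target is then no longer unique up to compact kernels (Remark~\ref{rmk:sharp}). Krupi\'nski and Pillay \cite{KP} have a universal property in which the comparison maps are again quasi-homomorphisms, and Machado \cite[\S3]{Mac2} has a related statement for quasi-models with additional properties.

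Our first aim is to recover both halves, for every commensurated approximate subgroup and with no error terms. Our second is to show that the Cauchy filters of \cite{RW} can be refined to means that multiply exactly. This is new for t.d.l.c.\ targets, and to our knowledge even for discrete ones.

For compact completions, our construction is Glasner's generalized Bohr compactification \cite[Chapter VIII]{Gla}. The group we use is the Hausdorff quotient of an Ellis group, whose locally compact version is due to Krupi\'nski and Pillay \cite{KP}. What is added here is a space on which this group acts freely and properly, and the exact classification that results.

\subsection{Statement of results}
Topological groups and locally compact spaces are Hausdorff. The group $G$ may be discrete.

\begin{defn}
A symmetric subset $\Lambda\ni 1$ of $G$ is a \textbf{commensurated approximate subgroup} if $\Lambda^2$ and each conjugate of $\Lambda$ can be covered by finitely many left translates of $\Lambda$. If $\Lambda$ is also open, its \textbf{size} $[\Lambda]$ is the family of all subsets of $G$ that can be so covered. Members of a size are called \textbf{bounded}.
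\end{defn}

Two points $x,y$ of a $G$-space $X$ are \textbf{proximal}, written $x\sim y$, if there is a net $(g_i)$ in $G$ such that $g_ix$ and $g_iy$ converge to the same point of $X$.

\begin{defn}\label{def:completion}
A \textbf{completion} of $G$ of size $\alpha$ is a pair $(X,H)$. Here $X$ is a non-empty locally compact space with a continuous left action of $G$, and $H$ is a locally compact group with a continuous, free and proper right action on $X$ commuting with $G$. We require the following:
\begin{enumerate}[(a)]
\item Every $G$-orbit is dense.
\item For every compact $C\subseteq X$, the set $\{g\in G\mid gC\cap C\neq\emptyset\}$ is bounded, and $AC$ is relatively compact for all bounded $A$.
\item For all $x,y\in X$ there is $h\in H$ with $x\sim yh$.
\end{enumerate}
A \textbf{morphism} $(X,H)\to(X',H')$ consists of a continuous $G$-map $\rho:X\to X'$ and a continuous homomorphism $\psi:H\to H'$ with $\rho(xh)=\rho(x)\psi(h)$.
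\end{defn}

The \textbf{base} $X/H$ is a compact minimal proximal $G$-space. If it is a point, then for $x\in X$ the equation $gx=x\phi(g)$ defines a continuous homomorphism $\phi:G\to H$ with dense image. Conversely, every such $\phi$ makes $(H,H)$ a completion, whose bounded sets are those with relatively compact image. The completions of \cite{RW} are thus the ones with $X/H$ a point and $H$ totally disconnected.

\begin{thm}[see \S\ref{sec:class}]\label{thm:main}
Let $G$ be a topological group and let $\alpha$ be any size of $G$.
\begin{enumerate}[(1)]
\item There is a completion $(\hat X_\alpha,\hat G_\alpha)$ of size $\alpha$ that has a morphism to every completion $(X,H)$ of size $\alpha$.
\item This morphism is unique up to translation by an element of $H$, and $\hat G_\alpha\to H$ is a quotient map with compact kernel.
\item The completions of size $\alpha$, up to isomorphism, correspond bijectively to the non-zero closed subalgebras of $C_0(\hat X_\alpha)$ that are invariant under $G$ and $\hat G_\alpha$.
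\end{enumerate}
\end{thm}

The Schlichting completion also has a counterpart. A \textbf{window} of $(X,H)$ is a function $\xi(g)=w(gx)$ on $G$, where $x\in X$ and $0\neq w\in C_c(X)$. An example is the indicator function of the preimage of a compact open subgroup under a homomorphism with dense image.

\begin{thm}[see \S\ref{sec:class}]\label{thm:sandwich}
Let $\xi$ be a window of some completion of $G$. All completions with window $\xi$ have the same size $\alpha$. One of them, $(X_\xi,G\ssl\xi)$, is such that for every completion $(X,H)$ with window $\xi$ there are morphisms
\[
(\hat X_\alpha,\hat G_\alpha)\longrightarrow (X,H)\longrightarrow (X_\xi,G\ssl \xi).
\]
They are unique up to translation, and both homomorphisms are quotient maps with compact kernel.
\end{thm}

The universal completion detects $\Lambda$ itself, and not only its size.

\begin{thm}[see \S\ref{sec:approx}]\label{thm:four}
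If $\alpha=[\Lambda]$, there is a non-empty open set $\Omega\subseteq \hat X_\alpha$ with $\{g\in G\mid g\Omega\cap\Omega\neq\emptyset\}\subseteq\Lambda^4$.
\end{thm}

The exponent $4$ is the one known under an amenability hypothesis \cite{MW}; we do not know whether it can be lowered. The same method yields Hrushovski's theorem, with the error set pulled back into $\Lambda^{10}$ (Corollary~\ref{cor:quasi}).

We turn to the second aim. A \textbf{mean} on $G$ is a finitely additive probability measure on all subsets of $G$. Means form a semigroup under convolution.

\begin{thm}[see \S\ref{sec:means}]\label{thm:means}
Let $\phi:G\to H$ be a homomorphism with dense image in any topological group. There are means $s(h)$ on $G$, for $h\in H$, such that
\[
s(h)*s(k)=s(hk)\qquad (h,k\in H)
\]
and $s(h)$ gives mass $1$ to $\phi\inv(O)$ for every neighborhood $O$ of $h$. The same holds for a completion $(X,H)$ and $x\in X$, with the sets $\{g\mid gx\in O\}$ for $O$ a neighborhood of $xh$.
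\end{thm}

Write $\Hcb^n$ for continuous bounded cohomology with trivial real coefficients, and $\Hb^n$ for the bounded cohomology of the underlying discrete group.

\begin{thm}[see \S\ref{sec:cohom}]\label{thm:cohom}
Let $\phi:G\to H$ be a homomorphism with dense image, where $H$ is either a t.d.l.c.\ group or a second countable locally compact group. For every $n$, the map $\phi^*:\Hcb^n(H)\to\Hb^n(G)$ has a linear left inverse that does not increase the seminorm. In particular, $\phi^*$ is injective and isometric.
\end{thm}

\begin{cor}\label{cor:free}
Every epimorphism of groups induces isometric injections on real bounded cohomology in all degrees. The space $\Hb^n(F_2)$ is infinite-dimensional for all $n\ge2$.
\end{cor}

Injectivity for epimorphisms in degree $2$ is due to Bouarich \cite{Bou}, and Farre \cite{Far} treated degree $3$ classes of dense representations into $\mathrm{PSL}_2(\mathbb{C})$. The statement about $F_2$ is classical for $n=2,3$. For $n\geq4$, non-vanishing has been a well-known open problem (see \cite{Heu}); the case $n=4$ was announced in \cite{Kas}. Section~\ref{sec:every} can be read independently of the others.

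\section{Preliminaries}

Until the end of \S\ref{sec:approx} we fix a size $\alpha=[\Lambda]$ of $G$. Right translates of $\Lambda$ are bounded, so $\alpha$ is closed under finite unions, products and inverses. Functions are real-valued.

\subsection{Spaces of a given size}
Let $S(G)$ be the greatest ambit of $G$. It is the compactification of $G$ given by the bounded functions $\varphi$ with $\sup_y|\varphi(gy)-\varphi(y)|\to0$ as $g\to1$. We use the following standard facts; see \cite{Pes}.

For a compact $G$-space $Z$ and $z\in Z$, the map $g\mapsto gz$ extends to a continuous map $p\mapsto pz$ on $S(G)$. This makes $S(G)$ a semigroup, and $(pq)z=p(qz)$. For $A,B\subseteq G$ we have $\ol A\,\ol B\subseteq\ol{AB}$, where bars denote closures in $S(G)$. If $V$ is an identity neighborhood of $G$, then $\ol{VA}$ is a neighborhood of $\ol A$, and $\ol A\cap\ol B\neq\emptyset$ implies $VA\cap B\ne\emptyset$.

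Put $S_\alpha:=\bigcup_{A\in\alpha}\ol A=G\ol\Lambda$. This is an open subsemigroup of $S(G)$, and each of its compact subsets lies in $\ol A$ for some bounded $A$.

A \textbf{$G$-space of size $\alpha$} is a non-empty locally compact $G$-space satisfying Definition~\ref{def:completion}(b). The space $S_\alpha$ is one, because $g\ol A\cap\ol A\ne\emptyset$ implies $g\in\Lambda AA\inv$. So are its non-empty closed invariant subsets. We let $S(G)$ act on the one-point compactification of any such space.

\begin{lem}\label{lem:proper}
Let $X$ be a $G$-space of size $\alpha$, and let $C,C'\subseteq X$ and $K\subseteq S_\alpha$ be compact.
\begin{enumerate}[(1)]
\item $KC$ is a relatively compact subset of $X$.
\item $\{p\in S(G)\mid pC\cap C'\ne\emptyset\}$ is a relatively compact subset of $S_\alpha$.
\item $\{x\in X\mid Kx\cap C\neq\emptyset\}$ is relatively compact in $X$.
\end{enumerate}
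\end{lem}
\begin{proof}
Take a bounded set $A$ with $K\subseteq\ol A$ and a compact neighborhood $C''$ of $C\cup C'$. The three sets lie, respectively, in the closure of $AC$, in the closure of $\{g\mid gC''\cap C''\ne\emptyset\}$, and in $A\inv C''$.
\end{proof}

Thus $S_\alpha$ acts on $X$, and $p\mapsto px$ is a proper map from $S_\alpha$ onto the closure of $Gx$. Continuous $G$-maps between spaces of size $\alpha$ commute with this action. Moreover, $x\sim y$ if and only if $px=py$ for some $p\in S_\alpha$.

\subsection{Minimal ideals}
Every non-empty invariant subset of $S_\alpha$ meets the compact set $\ol\Lambda$. By Zorn's lemma there is a minimal non-empty closed invariant subset $M\subseteq S_\alpha$. For $x\in M$, the set $Mx$ is closed and invariant, so $Mx=S_\alpha x=M$. Hence $\{p\in M\mid px=x\}$ is a non-empty compact semigroup, and by the Ellis--Numakura lemma it contains an idempotent $u$. We fix $M$ and $u$.

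As $M=Mu$, we have $yu=y$ for all $y\in M$. The monoid $\Gamma:=uM$ has identity $u$. It is a group, because $p\gamma=u$ with $p\in M$ gives $(up)\gamma=u$. It acts on $M$ on the right by homeomorphisms that commute with $G$.

\begin{lem}\label{lem:orbit}
Let $X$ be a $G$-space of size $\alpha$, with a right action of a group $H$ by homeomorphisms commuting with $G$. Then Definition~\ref{def:completion}(c) holds if and only if $uX$ is a single $H$-orbit. In this case $X/H$ is quasi-compact.
\end{lem}
\begin{proof}
The set $uX$ is $H$-invariant. If it is one orbit, then for all $x,y$ there is $h$ with $ux=u(yh)$, which gives (c). Conversely, assume (c) and let $x,y\in uX$. There are $h\in H$ and $p\in S_\alpha$ with $px=pyh$. Since $pu\in M$, there is $q\in M$ with $qpu=u$, and applying $q$ gives $x=yh$. Finally, for $x_0\in uX$ every $H$-orbit meets $\{x\mid ux=x_0\}$, which is relatively compact by Lemma~\ref{lem:proper}(3).
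\end{proof}

\section{Construction of the universal completion}

\subsection{The group}
This subsection adapts classical arguments of Furstenberg and Ellis; compare \cite{Gla} and \cite[\S3]{KP}. For $O,O'\subseteq M$, put
\[
[O,O']:=\{\gamma\in\Gamma\mid O\gamma\cap O'\neq\emptyset\}.
\]
For $g\in G$ and $\delta,\delta'\in\Gamma$ we have
\begin{equation}\label{eq:rules}
[gO,gO']=[O,O'],\qquad [O\delta,O'\delta']=\delta\inv[O,O']\delta',\qquad [O,O']\inv=[O',O].
\end{equation}

The sets $[O,O']$ with $O,O'$ open form a base for a topology $\tau$ on $\Gamma$. Indeed, suppose that $\gamma\in[O_i,O_i']$ for $i=1,2$, and put $P_i:=O_i\cap O_i'\gamma\inv$. By minimality, $P:=P_1\cap gP_2$ is non-empty for some $g\in G$. Then $[P,P\gamma]$ contains $\gamma$ and lies in both sets $[O_i,O_i']$.

By \eqref{eq:rules}, translations and inversion are $\tau$-homeomorphisms. The sets $[O,O]$, with $O$ non-empty, open and relatively compact, form a base of neighborhoods of $u$. We write $\cl$ for $\tau$-closure.

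Call $E\subseteq\Gamma$ \textbf{bounded} if it is relatively compact in $M$. Products of bounded sets are bounded.

\begin{lem}\label{lem:bounded}
If $C,C'\subseteq M$ are relatively compact, then $[C,C']$ is bounded. If $E\subseteq \Gamma$ is bounded, then $\cl(E)$ is bounded and $\tau$-quasi-compact.
\end{lem}
\begin{proof}
Suppose that $x\gamma=y$ with $x\in C$ and $y\in C'$. Choose $p\in M$ with $px=u$. Then $\gamma=py$, and Lemma~\ref{lem:proper} confines first $p$ and then $\gamma$ to compact sets that depend only on $C$ and $C'$. In particular, $u$ has a bounded symmetric $\tau$-neighborhood $V$, and $\cl(E)\subseteq EV$ is bounded.

For quasi-compactness, it suffices to show that if a net $(\gamma_i)$ in $\Gamma$ converges in $M$ to $y$, then it $\tau$-converges to $uy$. Let $uy\in[O,O']$ with $O,O'$ open. By minimality there is $g\in G$ with $gu\in O\cap O'(uy)\inv$. Then $p:=gu$ satisfies $pu\in O$ and $py\in O'$. Approximating $p$, we find $k\in G$ with $ku\in O$ and $ky\in O'$. Eventually $ku\gamma_i=k\gamma_i\in O'$, so $\gamma_i\in[O,O']$.
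\end{proof}

Let $\Gamma_0$ be the intersection of the sets $\cl(V)$ over all $\tau$-neighborhoods $V$ of $u$. If $E$ is $\tau$-open and $\gamma\in E$, then $\Gamma_0\subseteq\cl(\gamma\inv E)$. So $E\Gamma_0\subseteq\cl(E)$, and since right translations are continuous,
\begin{equation}\label{eq:sat}
\cl(E)\Gamma_0=\cl(E)\qquad\text{for every $\tau$-open }E\subseteq\Gamma.
\end{equation}
Hence $\Gamma_0$ is closed under products. It is also symmetric and conjugation invariant, so it is a normal subgroup. Give $\hat G_\alpha:=\Gamma/\Gamma_0$ the quotient topology, and let $\theta:\Gamma\to\hat G_\alpha$ be the quotient map, which is open.

\begin{prop}\label{prop:group}
$\hat G_\alpha$ is a locally compact group. A set $E\subseteq\Gamma$ is bounded if and only if $\theta(E)$ is relatively compact.
\end{prop}
\begin{proof}
If $\gamma\notin\Gamma_0$, there is a $\tau$-open $V\ni u$ with $\gamma\notin\cl(V)$. By \eqref{eq:sat}, $V\Gamma_0$ and $\Gamma\setminus\cl(V)$ are disjoint open unions of cosets. So $\hat G_\alpha$ is Hausdorff. By Lemma~\ref{lem:bounded}, bounded sets have relatively compact image, so $\hat G_\alpha$ is locally compact. Its multiplication is separately continuous. By Ellis's theorem \cite{Ell}, a locally compact Hausdorff group with separately continuous multiplication is a topological group.

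If $\theta(E)$ is relatively compact and $V\ni u$ is bounded and $\tau$-open, then finitely many left translates of the bounded set $V\Gamma_0\subseteq\cl(V)$ cover $E$.
\end{proof}

\subsection{The space}
For a function $w$ on $M$, put $w^\gamma(x):=w(x\gamma)$. Let $\mc C$ be the set of $w\in C_0(M)$ such that $w^\gamma$ depends only on $\theta(\gamma)$, and does so continuously in norm. This is a closed subalgebra, invariant under $G$ and $\Gamma$. The main point is that $\mc C$ is large.

\begin{lem}\label{lem:bump}
Let $O\subseteq M$ be non-empty, open and relatively compact. Let $W$ be a symmetric, open, relatively compact identity neighborhood of $\hat G_\alpha$, and put $\wt W:=\theta\inv(W)$. There is a non-zero $w\in\mc C$ such that $\Omega:=\{x\in M\mid w(x)\neq0\}$ satisfies
\[
[\Omega,g\Omega]\subseteq\wt W\,[O,gO]\,\wt W\qquad(g\in G).
\]
\end{lem}
\begin{proof}
Choose a non-zero $a\in C_c(M)$ supported in $O$, and $b\in C_c(\hat G_\alpha)$ supported in $W$ with $b(1)=1$, both with values in $[0,1]$. Define
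\[
F(x):=\sup_{\gamma\in\Gamma}a(x\gamma\inv)\,b(\theta(\gamma))\qquad(x\in M).
\]
Then $F$ is lower semicontinuous, $F\ge a$, and $F$ vanishes outside the relatively compact open set $O\wt W$. For $g\in G$ and $\delta\in\Gamma$,
\begin{equation}\label{eq:moduli}
|F(gx)-F(x)|\le\sup_y|a(gy)-a(y)|,\qquad |F(x\delta)-F(x)|\le\sup_h|b(h\theta(\delta))-b(h)|.
\end{equation}
Let $w$ be the least upper semicontinuous function with $w\geq F$. We claim that $w$ is continuous.

By the first inequality, $g\mapsto F(gu)$ extends to a continuous function $\wt F$ on $S(G)$. Given $x\in M$, take a net $g_i\to x$ in $G$. Then $g_iu\to xu=x$ in $M$, so
\[
F(x)\le\lim_i F(g_iu)=\wt F(x)\le w(x).
\]
Thus $\wt F|_M$ is a continuous function between $F$ and $w$. It therefore equals $w$, proving the claim.

Since $\delta$ acts by a homeomorphism, $w$ inherits the second inequality in \eqref{eq:moduli}. Hence $w\in\mc C$, and $\Omega$ lies in the closure of $O\wt W$. If the open set $\Omega\gamma\cap g\Omega$ is non-empty, then the open sets $O\wt W\gamma$ and $gO\wt W$ are both dense in it, so they meet. By \eqref{eq:rules}, $\gamma\in\wt W[O,gO]\wt W$.
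\end{proof}

\begin{prop}\label{prop:algebra}
Let $\mc A$ be a non-zero closed subalgebra of $\mc C$, invariant under $G$ and $\Gamma$. Let $X_{\mc A}$ be its spectrum and let $K_{\mc A}$ be the kernel of the action of $\hat G_\alpha$ on $\mc A$. Then $K_{\mc A}$ is compact, and $(X_{\mc A},\hat G_\alpha/K_{\mc A})$ is a completion of size $\alpha$. Moreover, $K_{\mc C}$ is trivial.
\end{prop}
\begin{proof}
By minimality, the functions in $\mc A$ have no common zero. The inclusion of $\mc A$ in $C_0(M)$ thus induces a proper surjection $\pi:M\to X_{\mc A}$. The groups $G$ and $\hat G_\alpha$ act norm-continuously on $\mc A$. So they act continuously on $X_{\mc A}$, with $\pi(gx\gamma)=g\pi(x)\theta(\gamma)$. Conditions (a) and (b) pass from $M$ to $X_{\mc A}$.

For compact $C\subseteq X_{\mc A}$, the closed set $\{h\mid Ch\cap C\ne\emptyset\}$ equals $\theta([\pi\inv C,\pi\inv C])$. It is compact by Lemma~\ref{lem:bounded} and Proposition~\ref{prop:group}. So the action of $\hat G_\alpha$ is proper and $K_{\mc A}$ is compact. An element fixing one point fixes a dense $G$-orbit, so $\hat G_\alpha/K_{\mc A}$ acts freely. The set $uX_{\mc A}=\pi(\Gamma)$ is a single orbit, and Lemma~\ref{lem:orbit} gives (c).

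Finally, let $\theta(\gamma)\in K_{\mc C}$. In the notation of Lemma~\ref{lem:bump}, $\Omega\gamma=\Omega$, so $\theta(\gamma)\in W\theta([O,O])W$. These sets form a base of identity neighborhoods, so $\theta(\gamma)=1$.
\end{proof}

We define $\hat X_\alpha:=X_{\mc C}$ and identify $C_0(\hat X_\alpha)$ with $\mc C$.

\section{Classification of completions}\label{sec:class}

\begin{lem}\label{lem:morphism}
Let $(\rho,\psi):(X,H)\to(X',H')$ be a morphism between completions of size $\alpha$. Then $\rho$ is a proper surjection and $\psi$ is a quotient map with compact kernel. Every morphism between these completions is of the form $(\rho(\cdot)k,\,k\inv\psi(\cdot)k)$ for some $k\in H'$.
\end{lem}
\begin{proof}
Fix $x_0\in uX$. The maps $p\mapsto px_0$ and $p\mapsto p\rho(x_0)=\rho(px_0)$ are proper surjections defined on $S_\alpha$, so $\rho$ is a proper surjection. By Lemma~\ref{lem:orbit}, it maps $uX=x_0H$ onto $uX'=\rho(x_0)H'$. The orbit maps of a free proper action are closed embeddings. Hence $\psi$ is proper and surjective, and so it is a quotient map with compact kernel.

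If $(\rho',\psi')$ is another morphism, then $\rho'(x_0)\in uX'$, so $\rho'(x_0)=\rho(x_0)k$ for some $k\in H'$. Density of $Gx_0$ gives $\rho'=\rho(\cdot)k$, and freeness then determines $\psi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:algebra}, $(\hat X_\alpha,\hat G_\alpha)$ is a completion of size $\alpha$. Let $(X,H)$ be another, and fix $x_0\in uX$. The map $\rho_0:M\to X$, $p\mapsto px_0$, is a proper surjective $G$-map. By Lemma~\ref{lem:orbit}, the equation $\gamma x_0=x_0\psi_0(\gamma)$ defines a map $\psi_0:\Gamma\to H$. It is a homomorphism, and $\rho_0(p\gamma)=\rho_0(p)\psi_0(\gamma)$.

Let $W$ be an identity neighborhood of $H$. As the action is free and proper, there is an open set $P\ni x_0$ with $\{h\mid Ph\cap P\neq\emptyset\}\subseteq W$. Then $\psi_0([\rho_0\inv P,\rho_0\inv P])\subseteq W$. So $\psi_0$ is $\tau$-continuous. Since $H$ is Hausdorff, $\psi_0$ factors through a continuous homomorphism $\psi:\hat G_\alpha\to H$. It follows that
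\[
\mc A:=\{w\circ\rho_0\mid w\in C_0(X)\}
\]
is contained in $\mc C$. Hence $\rho_0$ factors through a continuous map $\rho:\hat X_\alpha\to X$, and $(\rho,\psi)$ is a morphism. This proves (1), and (2) follows from Lemma~\ref{lem:morphism}.

By (2), $\mc A$ does not depend on the choice of morphism. The spectrum of $\mc A$ is $X$, and $\ker\psi=K_{\mc A}$ because $H$ acts freely. So $(X,H)$ is isomorphic to $(X_{\mc A},\hat G_\alpha/K_{\mc A})$. Together with Proposition~\ref{prop:algebra}, this proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sandwich}]
Let $\xi(g)=w(gx)$ be a window of a completion $(X,H)$ of size $\alpha$. The set $E:=\{g\mid\xi(g)\ne0\}$ is bounded. If $A$ is bounded, then finitely many $G$-translates of $\{w\neq0\}$ cover $Ax$, so finitely many left translates of $E$ cover $A$. Thus $\xi$ determines $\alpha$.

Lifting along $M\to X$, we may regard $w$ as an element of $\mc C$ and $x$ as a point of $M$. Let $\mc A_\xi$ be the closed algebra generated by the translates of $w$ under $G$ and $\Gamma$. It is contained in the algebra corresponding to $(X,H)$, and $\xi$ is a window of $X_\xi:=X_{\mc A_\xi}$. Put $G\ssl\xi:=\hat G_\alpha/K_{\mc A_\xi}$. The morphisms now come from the inclusions of algebras, and Lemma~\ref{lem:morphism} applies to them.

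It remains to see that $\mc A_\xi$ depends only on $\xi$. Suppose that also $\xi(g)=w'(gx')$, with $w'\in\mc C$ and $x'\in M$. By continuity, $w(px)=w'(px')$ for all $p\in S_\alpha$. Write $ux'=ux\gamma$ with $\gamma\in\Gamma$ and take $p=gu$. We get $w(gux)=w'(gux\gamma)$ for all $g\in G$. Hence $w=(w')^\gamma$, and $w'$ generates the same algebra as $w$.
\end{proof}

\begin{rmk}
Let $H$ be a t.d.l.c.\ completion in the sense of \cite{RW}, and let $\mc S$ be the set of preimages of its compact open subgroups. The translates of the indicator functions of these subgroups separate the points of $H$. So $H$ corresponds to the algebra generated by the $\mc A_{1_V}$ with $V\in\mc S$, which recovers the classification by filters in \cite{RW}. The Belyaev completion of $(G,U)$ arises from all open subgroups $V$ commensurate with $U$. The group $G\ssl 1_U$ is the Schlichting completion.
\end{rmk}

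\section{Completions and approximate subgroups}\label{sec:approx}

Let $O$ be the interior in $M$ of $M\cap\ol\Lambda$. It is non-empty, since finitely many translates of this closed set cover a compact neighborhood in $M$. Put
\[
N:=\{g\in G\mid gO\cap O\ne\emptyset\},\qquad V:=[O,O].
\]
The set $N$ is open, symmetric and bounded.

\begin{lem}\label{lem:N}
\begin{enumerate}[(1)]
\item $N^j\subseteq\Lambda^{2j}$ for all $j\ge2$.
\item If $\gamma\in[O,gO]$, then $O\gamma\subseteq NgO$. In particular, $OV\subseteq NO$.
\item If $y\sim z$ in $M$, then $y,z\in lO$ for some $l\in G$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $g\in N$, then $g\ol\Lambda$ meets $\ol\Lambda$, so every neighborhood of $g$ meets $\Lambda^2$. Thus $N\cap\Lambda^2$ is open and dense in $N$. Now suppose that $D_i$ is open and dense in an open set $N_i\subseteq G$, for $i=1,2$. For $g\in N_1N_2$, the sets $D_1$ and $gD_2\inv$ meet inside $N_1\cap gN_2\inv$. So $N_1N_2=D_1D_2$, and (1) follows by induction.

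(2) Let $y\in O$. By minimality there is $k\in G$ with $ky\in O\cap gO\gamma\inv$. Then $k\in N$ and $y\gamma\in k\inv gO$.

(3) Take $p\in S_\alpha$ with $py=pz$. After translating $p$ by an element of $G$, this point lies in $O$. Now take $l\inv\in G$ close to $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Apply Lemma~\ref{lem:bump} to $O$, with $W$ so small that $W^2\subseteq\theta(V)$. By \eqref{eq:sat}, $\wt W^2\subseteq\cl(V)$. The resulting set $\Omega$ is the preimage of a non-empty open subset of $\hat X_\alpha$.

Suppose that $g\Omega\cap\Omega\neq\emptyset$. Then $u\in\wt W[O,gO]\wt W$. So the $\tau$-open set $[O,gO]$ meets $\cl(V)$, and hence meets $V$. Therefore $gO$ meets $OV\subseteq NO$, and $g\in N^2\subseteq\Lambda^4$.
\end{proof}

The next statement is Hrushovski's theorem \cite[Theorem 4.2]{Hru} with a smaller exponent, using essentially the map of \cite{KP}. The preimage of the error set is placed in $\Lambda^{12}$ in \cite{Hru} and in $\Lambda^{30}$ in \cite{KP}. Those papers also treat definable approximate subgroups, which we do not.

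\begin{cor}\label{cor:quasi}
There are a map $f:G\to\hat G_\alpha$, a compact symmetric conjugation invariant set $\Delta\subseteq\hat G_\alpha$ and an identity neighborhood $W\subseteq\hat G_\alpha$ such that:
\begin{enumerate}[(1)]
\item $f(gk)\in f(g)f(k)\Delta$ for all $g,k\in G$;
\item $A\subseteq G$ is bounded if and only if $f(A)$ is relatively compact;
\item $f\inv(W\Delta^n)\subseteq\Lambda^{4n+6}$ for all $n\ge0$.
\end{enumerate}
\end{cor}
\begin{proof}
Fix $x\in O$ and define $f_0:G\to\Gamma$ by $ugx=uxf_0(g)$, so that $gx\sim xf_0(g)$. Put
\[
D:=\{(uy)\inv(uz)\mid y,z\in M,\ y\sim z\},\qquad f:=\theta\circ f_0,\qquad W:=\theta(V),
\]
and let $\Delta$ be the closure of $\theta(D)$. The set $D$ is symmetric and conjugation invariant. The pair $gxf_0(k)\sim gkx$ shows that $(f_0(g)f_0(k))\inv f_0(gk)\in D$, which gives (1). Part (2) follows from $uAx=uxf_0(A)$, Lemma~\ref{lem:proper} and Proposition~\ref{prop:group}.

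Let $\delta=(uy)\inv(uz)$ with $y\sim z$. Then $y\sim z\sim y\delta$, so there are $l,l'\in G$ with $y,z\in lO$ and $z,y\delta\in l'O$. Thus $l\inv l'\in N$ and $\delta\in[O,l\inv l'O]$. By Lemma~\ref{lem:N}(2), $OD\subseteq N^2O$. Hence $D$ is bounded, $\Delta$ is compact, and $OVD^n\subseteq N^{2n+1}O$.

Suppose that $f(g)\in W\Delta^n$. Since $W$ is open, $W\Delta^n=\theta(VD^n)$, so $f_0(g)\in\cl(VD^n)$ by \eqref{eq:sat}. Choose $l$ with $gx,\,xf_0(g)\in lO$. The $\tau$-open set $[O,lO]$ contains $f_0(g)$, so it meets $VD^n$. It follows that $l\in N^{2n+2}$. As $l\inv g\in N$, we get $g\in N^{2n+3}\subseteq\Lambda^{4n+6}$.
\end{proof}

\begin{rmk}\label{rmk:sharp}
Three natural variants of Theorem~\ref{thm:main} are false.
\begin{enumerate}[(1)]
\item One cannot require the base to be a point. For a suitable Brooks quasimorphism $q$ on $F_2$, the sets on which $q$ is bounded form a size, and no homomorphism to a locally compact group has this size \cite[\S1]{Mac1}.
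\item Condition (c) cannot be dropped. For $G=X=\Rb$, one could then take $H=\Rb$ or $H=\Zb$.
\item Completions cannot be replaced by quasi-homomorphisms. Let $G$ be the universal cover of $\mathrm{PSL}_2(\Rb)$, let $\alpha$ consist of the relatively compact sets, and let $t$ be the translation number. The identity of $G$ and the map $g\mapsto(\bar g,t(g))\in\mathrm{PSL}_2(\Rb)\times\Rb$ both have cobounded image and satisfy Corollary~\ref{cor:quasi}(1) and (2). The two targets are not isomorphic and have no non-trivial compact normal subgroups. So they are not quotients of one group by compact normal subgroups.
\end{enumerate}
\end{rmk}

\section{Properties of every completion}\label{sec:every}

\subsection{Groups of means}\label{sec:means}
We view means as positive unital functionals on $\ell^\infty(G)$, with the weak* topology. Convolution is given by
\[
(m*m')(\varphi):=\int\Big(\int\varphi(gg')\,dm'(g')\Big)dm(g).
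\]
It is associative, and $m\mapsto m*m'$ is continuous and affine for each $m'$. The next lemma is a form of Hamana's rigidity argument \cite{Ham}; the semigroup formulation is due to Marrakchi \cite{Mar}.

\begin{lem}\label{lem:convex}
Every non-empty compact convex semigroup $S$ of means contains an idempotent $e$ with $e*m*e=e$ for all $m\in S$.
\end{lem}
\begin{proof}
Let $L$ be a minimal non-empty closed left ideal of $S$ and let $x\in L$. Then $L=S*x$, so $L$ is convex. By the Markov--Kakutani theorem, the map $y\mapsto y*x$ has a fixed point in $L$. Its fixed points in $L$ form a closed left ideal, which must be $L$. So $y*x=y$ for all $x,y\in L$. Any $e\in L$ will do, since $m*e\in L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:means}]
In the first case put $X:=H$ and $x:=1$, with $G$ acting through $\phi$. In both cases, $G$ and $H$ act on $X$ by commuting homeomorphisms and $Gx$ is dense. For $h\in H$, let $S_h$ be the set of means giving mass $1$ to $\{g\mid gx\in O\}$ for every neighborhood $O$ of $xh$. This set is compact and convex. By density it contains an ultrafilter.

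We claim that $S_h*S_k\subseteq S_{hk}$. Let $m\in S_h$ and $m'\in S_k$, and let $O\ni xhk$ be open. The set of $g$ with $gxk\in O$ has $m$-mass $1$. For each such $g$, the set $g\inv O$ is a neighborhood of $xk$, so $\{g'\mid gg'x\in O\}$ has $m'$-mass $1$. This proves the claim.

Take $e\in S_1$ as in Lemma~\ref{lem:convex}. Let $m_1,m_2\in S_h$ and $m'\in S_{h\inv}$. Since $m_1*e*m'$ and $m'*e*m_2$ lie in $S_1$, we have
\[
e*m_1*e=(e*m_1*e)*(e*m'*e)*(e*m_2*e)=e*m_2*e.
\]
So $e*S_h*e$ consists of a single element $s(h)$ of $S_h$. Finally, $s(h)*s(k)\in e*S_{hk}*e$, so $s(h)*s(k)=s(hk)$.
\end{proof}

\subsection{Bounded cohomology}\label{sec:cohom}
Recall that $\Hcb^\bullet(H)$ is the cohomology of the bounded continuous functions $H^n\to\Rb$ under the bar differential, with the seminorm induced by the supremum norm. Equivalently, one may use invariant bounded continuous functions on $H^{n+1}$. Let $j_H:\Hcb^\bullet(H)\to\Hb^\bullet(H)$ be the map that forgets continuity. We call a linear map \textbf{contractive} if it does not increase the seminorm.

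\begin{prop}\label{prop:retract}
Let $\phi:G\to H$ be a homomorphism with dense image in a topological group. There is a contractive map $T:\Hb^\bullet(G)\to\Hb^\bullet(H)$ with $T\circ\phi^*=j_H$.
\end{prop}
\begin{proof}
Take $s$ from Theorem~\ref{thm:means}. For bounded $\eta:G^n\to\Rb$, define
\[
T\eta(h_1,\dots,h_n):=\int\!\cdots\!\int\eta(g_1,\dots,g_n)\,ds(h_n)(g_n)\cdots ds(h_1)(g_1),
\]
integrating first over $g_n$ and last over $g_1$. Clearly $\|T\eta\|\le\|\eta\|$. We check that $T$ commutes with each term of
\[
d\eta(g_1,\dots,g_{n+1})=\eta(g_2,\dots,g_{n+1})+\sum_{i=1}^n(-1)^i\eta(\dots,g_ig_{i+1},\dots)+(-1)^{n+1}\eta(g_1,\dots,g_n).
\]
For the two outer terms this holds because means have mass $1$. In the $i$-th inner term, fix $g_1,\dots,g_{i-1}$ and integrate out $g_{n+1},\dots,g_{i+2}$. What remains is a function of $g_ig_{i+1}$. Integrating it over $g_{i+1}$ and then over $g_i$ is the same as integrating it against $s(h_i)*s(h_{i+1})=s(h_ih_{i+1})$. Hence $Td=dT$.

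If $\omega$ is a bounded continuous function on $H^n$ and $\eta=\phi^*\omega$, then the successive integrations replace each $\phi(g_i)$ by $h_i$. So $T\phi^*\omega=\omega$.
\end{proof}

This already proves Theorem~\ref{thm:cohom} for discrete $H$. In general, it remains to split $j_H$.

\begin{prop}\label{prop:tdlc}
If $H$ is a t.d.l.c.\ group, then $j_H$ has a contractive left inverse.
\end{prop}
\begin{proof}
Let $U$ be a compact open subgroup. Let $B$ be the Furstenberg boundary of $U$ regarded as a discrete group, and put $E:=C(B)$. We use three facts.
\begin{enumerate}[(i)]
\item $E$ is $U$-injective \cite{Ham,KK}. In particular, there is a $U$-equivariant positive map $P:\ell^\infty(U,E)\to E$ that sends each constant function to its value. Here $(vF)(y)=v\cdot F(v\inv y)$.
\item Since $U$ is commensurated, its action on $B$ extends to an action of $H$ by homeomorphisms \cite[Theorem 3.1]{LS}.
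\item Finite index subgroups of $U$ act minimally on $B$ \cite[Lemma II.3.2]{Gla}.
\end{enumerate}
For a coset $x=gU$, define $P_x:\ell^\infty(x,E)\to E$ by
\[
P_xF:=g\cdot P\big(v\mapsto g\inv\cdot F(gv)\big).
\]
By (i), this does not depend on the choice of $g$. It sends constants to their values, and $P_{hx}(hF)=h\cdot P_xF$ for $h\in H$.

Let $\eta$ be any invariant bounded real function on $H^{n+1}$, regarded as taking values in $E$. For $x_0,\dots,x_n\in H/U$, put
\[
Q\eta(x_0,\dots,x_n):=P_{x_0}\cdots P_{x_n}\eta\in E,
\]
where $P_{x_i}$ acts on the $i$-th variable restricted to $x_i$. The map $Q$ has norm at most $1$. It commutes with the homogeneous differential, because $P_x$ preserves constants. Moreover,
\[
Q\eta(hx_0,\dots,hx_n)=h\cdot Q\eta(x_0,\dots,x_n)\qquad(h\in H).
\]
The stabilizer of $(x_0,\dots,x_n)$ is open, so it contains a finite index subgroup of $U$. By (iii), $Q\eta(x_0,\dots,x_n)$ is a constant function on $B$. Thus $Q\eta$ is an invariant real function on $(H/U)^{n+1}$, and in particular a continuous cochain on $H$.

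If $\eta$ already factors through $(H/U)^{n+1}$, then $Q\eta=\eta$. As $U$ is compact, every class in $\Hcb^n(H)$ has a representative of this kind \cite[Theorem 7.4.5]{Mon}. So $Q$ induces a left inverse of $j_H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cohom}]
For t.d.l.c.\ groups, combine Propositions~\ref{prop:retract} and~\ref{prop:tdlc}. Now let $H$ be second countable, with amenable radical $R$. Inflation $\Hcb^\bullet(H/R)\to\Hcb^\bullet(H)$ is an isometric isomorphism \cite[Corollary 8.5.2]{Mon}, and $G$ has dense image in $H/R$. So we may assume that $R$ is trivial.

Then $H$ has an open subgroup of finite index of the form $S\times D$, where $S$ is a connected semisimple Lie group with trivial center and $D$ is t.d.l.c.\ \cite[Theorem 3.3.3]{BM}. By \cite{Bor}, $S$ has a cocompact lattice $\Sigma$. The closed subgroup $H_1:=\Sigma\times D$ is t.d.l.c., and $H/H_1$ carries an invariant probability measure. Hence restriction $\Hcb^\bullet(H)\to\Hcb^\bullet(H_1)$ has a contractive left inverse, the transfer \cite[Proposition 8.6.2]{Mon}. The composite
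\[
\Hb^\bullet(G)\xrightarrow{\ T\ }\Hb^\bullet(H)\xrightarrow{\ \mathrm{res}\ }\Hb^\bullet(H_1)\xrightarrow{\ Q\ }\Hcb^\bullet(H_1)\xrightarrow{\ \mathrm{transfer}\ }\Hcb^\bullet(H)
\]
is a contractive left inverse of $\phi^*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
The first assertion is the discrete case of Theorem~\ref{thm:cohom}. For the second, let $n\ge2$ and let $L$ be the group of orientation-preserving isometries of hyperbolic $n$-space. The signed volume of geodesic simplices defines a class in $\Hcb^n(L)$. It is non-zero, since on a torsion-free cocompact lattice it gives the volume class of a closed manifold. For $k\ge1$, its pullbacks along the $k$ projections $L^k\to L$ are linearly independent, as one sees by restricting to the factors.

Every connected semisimple Lie group has a dense subgroup generated by two elements \cite{Kur}. So there is a homomorphism $F_2\to L^k$ with dense image, and Theorem~\ref{thm:cohom} gives $\dim\Hb^n(F_2)\ge k$ for all $k$.
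\end{proof}

\end{document}
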